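\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{tikz}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\re}{Re}

\title[Some triangles require four colors]{Some Triangles Require Four Colors - a counterexample to a conjecture of Graham}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that there exist triangles $T$ such that every $3$-coloring of the plane contains a monochromatic congruent copy of $T$. This disproves a conjecture of Graham.
\end{abstract}
\maketitle

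\section{\bf Introduction}

In the 1970s, Erd\H{o}s, Graham, Montgomery, Rothschild, Spencer and Straus \cite{EGMRSS} began to study colorings of the plane in which no congruent copy of a given triangle $T$ has three vertices of the same color. We write $\chi(\mathbb{E}^2,T)$ for the least number of colors in such a coloring. The color classes are arbitrary sets, and mirror images count as congruent.

The hexagonal coloring that avoids one distance gives $\chi(\mathbb{E}^2,T)\le 7$, and alternating strips show that two colors are enough when $T$ is equilateral. It was conjectured in \cite{EGMRSS} that every other triangle needs at least three. Shader \cite{shader} proved this for right triangles. Rauch-M\"uller and Sagdeev \cite{RS} survey the other known cases and report that a general proof has been announced.

In the opposite direction, Graham \cite{graham} conjectured that $\chi(\mathbb{E}^2,T)\le 3$ for every triangle $T$. Suitable $3$-colorings were found by Graham and Tressler \cite{GT} for three equally spaced collinear points, and by Aichholzer and Perz \cite{AP} and Mundinger, Zimmer, Kiem, Spiegel and Pokutta \cite{MZKSP} for large families of triangles. The conjecture is listed as open in \cite{RS}. We prove that it is false.

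\begin{theorem}\label{main}
There exists $\delta>0$ with the following property. Let $T$ be a triangle with algebraic side lengths, whose smallest angle is less than $\delta$ and whose largest angle is within $\delta$ of $120^\circ$ or of $150^\circ$. Then $\chi(\mathbb{E}^2,T)\ge 4$.
\end{theorem}

For all large integers $n$, the theorem applies to the triangle with sides $1$, $n$, $\sqrt{n^2+n+1}$, and to the triangle with integer sides $2n+1$, $3n^2+2n$, $3n^2+3n+1$. Both have an angle of $120^\circ$.

From now on we assume that the theorem fails. After scaling and passing to a subsequence, we obtain triangles $T_n$ with algebraic vertices
\[
0,\quad \eps_ne^{i\gamma_n},\quad 1,\qquad\text{where } 0<\eps_n\to 0 \ \text{ and }\ \gamma_n\to\gamma\in\{\pi/6,\pi/3\},
\]
and for each $n$ a $3$-coloring with no monochromatic copy of $T_n$. We reach a contradiction through four assertions, which are made precise in the corresponding sections.

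\smallskip
{\bf (a)} \emph{These colorings give rise to a limiting random coloring, in which each color has a coarse density, at the scale of the long sides, and a fine density, at the scale of the short side. Given the coarse densities, and the fine densities near the short side of a triangle, the colors of its vertices are pairwise independent.}

{\bf (b)} \emph{Every coarse density is less than $1/2$. Moreover, the fine density of a color and its coarse density one unit away add up to at most $1$.}

{\bf (c)} \emph{The bounds in {\bf (b)} force all the densities, coarse and fine, to equal $1/3$.}

{\bf (d)} \emph{There is a configuration of ten points which rules out the case that all densities equal $1/3$.}
\smallskip

The plan resembles that of the proof by Exoo and Ismailescu \cite{EI} of de Grey's theorem \cite{degrey} that the plane is not $4$-colorable. They pass through an auxiliary distance to force a special pattern, and then block that pattern with a separate configuration. For us the auxiliary distance is the short side of the triangle, and the forcing acts on densities instead of colors.

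Several ideas come from earlier work. Bessel function estimates were applied to distance-avoiding sets by de Oliveira Filho and Vallentin \cite{OV}, and to triangles in measurable $2$-colorings by Shkredov \cite{shkredov}. Bukh \cite{bukh} exploited the independence of widely separated scales. The passage from an arbitrary coloring to an invariant random one, whose irregular part is uncorrelated, follows OpenAI's proof \cite{openai} that the plane is not $5$-colorable.

We use one theorem of that preprint without reproving it. Identify the plane with $\mathbb{C}$, and let $\A\subset\mathbb{C}$ be the field of algebraic numbers. Let $D$ be the compact group of all characters of the discrete additive group $\A$. Let $C\subset D$ be the Borel set of characters of the form $x\mapsto e^{i\ip{\xi}{x}}$ with $\xi\in\mathbb{C}$, where $\ip{\xi}{x}=\re(\xi\overline{x})$.

\begin{theorem}[{\cite[Theorem 2.3]{openai}; also stated in \cite{KKV}}]\label{rigidity}
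Let $\nu$ be a Borel probability measure on $D$ which is invariant under $d(\cdot)\mapsto d(u\,\cdot)$ for every $u\in\A$ with $|u|=1$. If $\nu(C)=0$, then $\nu$ is the Haar measure of $D$.
\end{theorem}

Our three colors are the numbers $1,\omega,\omega^2$, where $\omega=e^{2\pi i/3}$. A probability distribution $(p_c)$ on the colors is identified with its mean $p=\sum_c p_c\,c$, a point of the triangle $\Delta=\operatorname{conv}\{1,\omega,\omega^2\}$. Thus
\begin{equation}\label{notation}
p_c=\frac{1+2\ip{p}{c}}{3},\qquad |p|^2=\frac{3\sum_c p_c^2-1}{2},
\end{equation}
and the uniform distribution is $p=0$. The Bessel function $J_0$ satisfies $|J_0|\le J_0(0)=1$ and tends to $0$ at infinity. We also need the standard bounds
\begin{equation}\label{bessel}
J_0(\xi)\ge -0.403\ \text{ and }\ J_0(\xi)\ge 1-\xi^2/4\ \text{ for } \xi\ge 0,\qquad J_0(\xi)\le 0.301\ \text{ for }\xi\ge 2.41.
\end{equation}

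\section{\bf Proof of assertion (a)}

\begin{claim}\label{finite}
For every $n$ there is a random $3$-coloring $f_n$ of $\A$ with no monochromatic copy of $T_n$, whose law is invariant under the motions $x\mapsto ux+b$ $(u,b\in\A$, $|u|=1)$ and under multiplication of all colors by $\omega$. Moreover, there is a measure $\sigma_n$ on $[0,\infty)$, of mass at most $1$, such that
\[
\Ex\, f_n(x)\overline{f_n(y)}=\int J_0(|x-y|\xi)\,d\sigma_n(\xi)\qquad\text{whenever }x\ne y.
\]
\end{claim}

\begin{proof}
The $3$-colorings of $\A$ with no monochromatic copy of $T_n$ form a nonempty compact space. The listed symmetries generate a solvable, hence amenable, group acting on it. So there is an invariant probability measure, which we take as the law of $f_n$.

The function $x\mapsto\Ex\, f_n(x)\overline{f_n(0)}$ is positive definite. By Bochner's theorem it equals $\int_D d(x)\,d\nu(d)$ for a unique probability measure $\nu$, and $\nu$ is invariant under algebraic rotations. By Theorem \ref{rigidity}, the part of $\nu$ outside $C$ is a multiple of Haar measure, so it contributes $0$ when $x\ne0$. The part on $C$ is a finite measure on the frequencies $\xi\in\mathbb{C}$. It is invariant under a dense set of rotations, and therefore under all rotations. Let $\sigma_n$ be its image under $\xi\mapsto|\xi|$. The formula follows by integrating over the argument of $\xi$.
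\end{proof}

Fix a nonprincipal ultrafilter on the positive integers. All limits in $n$ are taken along it. A \emph{site} is a bounded sequence $x=(x_n)$ in $\A$. We operate on sites termwise, regard elements of $\A$ as constant sites, and write $\eps=(\eps_n)$. Three sites form a \emph{forbidden triple} if, for every $n$, their $n$-th terms form a congruent copy of $T_n$.

For any finite list of sites $x,y,\dots$, the law of $(f_n(x_n),f_n(y_n),\dots)$ has a limit. These limits are consistent, so by Kolmogorov's extension theorem they define a random coloring $f$ of the sites. Each forbidden triple is monochromatic with probability $0$. The law of $f$ is invariant under multiplication of the colors by $\omega$, and under every motion $g(x)=ux+b$, where $u,b$ are sites and $|u_n|=1$ for all $n$. We write $U_g$ for the induced operator on random variables. It satisfies $U_gf(x)=f(g(x))$, and it preserves products and expectations.

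There are two \emph{scales}, $s=1$ and $s=\eps$. For each of them put
\[
d_s(x,y)=\lim |x_n-y_n|/s_n\in[0,\infty].
\]
The images of the $\sigma_n$ under $\xi\mapsto s_n\xi$ have a weak limit on the compact interval $[0,\infty]$. Let $\mu_s$ be the restriction of this limit to $[0,\infty)$, and define the continuous function
\[
\rho_s(r)=\int J_0(r\xi)\,d\mu_s(\xi),\qquad r\ge0.
\]
If $r_n\to r\in(0,\infty)$, then $J_0(r_n\xi)\to J_0(r\xi)$ uniformly in $\xi$, and these functions vanish at infinity. Hence
\begin{equation}\label{pair}
\Ex\, f(x)\overline{f(y)}=\rho_s(d_s(x,y))\qquad\text{if }0<d_s(x,y)<\infty.
\end{equation}
For all $R,\eta>0$ we have $\mu_1([0,R))\le\lim\sigma_n([0,R))\le\mu_\eps([0,\eta])$. So $\mu_\eps$ has an atom at $0$ whose mass is at least the total mass of $\mu_1$. Put $M=\rho_1(0)$ and $V=\rho_\eps(0)-M$. Then \eqref{bessel} gives
\begin{equation}\label{MV}
M\ge0,\qquad V\ge 0,\qquad \rho_\eps(1)\ge M-0.403\,V.
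\end{equation}

\begin{claim}\label{densities}
For each scale $s$ and each site $x$ there is a $\Delta$-valued random variable $\widetilde f_s(x)$ such that the following hold whenever $r=d_s(x,y)$ is finite.
\begin{enumerate}
\item[(i)] $\Ex\,\widetilde f_s(x)\overline{\widetilde f_s(y)}=\rho_s(r)$. In particular, $\Ex|\widetilde f_s(x)-\widetilde f_s(y)|^2=2\rho_s(0)-2\rho_s(r)$.
\item[(ii)] $\Ex|f(x)-\widetilde f_s(x)|^2=1-\rho_s(0)$. If $r>0$, then $f(x)-\widetilde f_s(x)$ and $f(y)-\widetilde f_s(y)$ are orthogonal.
\item[(iii)] $U_g\widetilde f_s(x)=\widetilde f_s(g(x))$ for every motion $g(x)=ux+b$ with constant $u$.
\end{enumerate}
\end{claim}

\begin{proof}
For $v\in\A$ with $|v|=1$, consider the averages
\[
F_N(x,v)=\frac1N\sum_{k=1}^N f\Big(x+\frac{ksv}{N^2}\Big).
\]
Expand $\Ex\,F_N(x,v)\overline{F_{N'}(y,v')}$. The pairs of sites at $d_s$-distance $0$ account for a fraction at most $1/N$ of the terms. By \eqref{pair}, every other term equals $\rho_s(r')$ for some $r'$ with $|r'-r|\le 1/N+1/N'$. Therefore
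\[
\Ex\,F_N(x,v)\overline{F_{N'}(y,v')}\to\rho_s(r)\qquad\text{as }N,N'\to\infty.
\]
In the same way, $\Ex\,F_N(x,v)\overline{f(y)}\to\rho_s(r)$. Taking $y=x$ in the first limit, we see that $F_N(x,v)$ converges in $L^2$ and that its limit does not depend on $v$. Call the limit $\widetilde f_s(x)$. The two limits give (i) and (ii), and (iii) follows from $U_gF_N(x,v)=F_N(g(x),uv)$.
\end{proof}

For $X,a\in\A$ we define the \emph{coarse density} and the \emph{fine density} by
\[
m(X)=\widetilde f_1(X),\qquad p(a)=\widetilde f_\eps(\eps a).
\]
These are random probability distributions on the colors, with entries $m_c(X)$ and $p_c(a)$. Let $\cM$ be the $\sigma$-algebra generated by all the $m(X)$. Let $\cG$ be generated by $\cM$ and all the $p(a)$.

We call $x$ a \emph{near site at $a\in\A$} if $\lim x_n/\eps_n=a$. We call $y$ a \emph{far site at $Y\in\A$} if $\lim y_n=Y$ and $|Y|=1$. For such sites, Claim \ref{densities}(i) gives $\widetilde f_\eps(x)=p(a)$, $\widetilde f_1(x)=m(0)$ and $\widetilde f_1(y)=m(Y)$.

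\begin{claim}\label{independence}
Let $x,x'$ be near sites at distinct points $a,a'$, and let $y$ be a far site at $Y$. Conditionally on $\cG$, the colors $f(x),f(x'),f(y)$ are pairwise independent, with distributions $p(a),p(a'),m(Y)$. Also, $\Ex(p(a)\mid\cM)=m(0)$.
\end{claim}

\begin{proof}
Choose distinct $u_j\in\A$ with $|u_j|=1$ and $u_j\to1$. Let $U_j$ be the operator induced by the rotation by $u_j$ about the site $x$. For $X,b\in\A$, Claim \ref{densities} gives
\[
U_jf(x)=f(x),\qquad U_jm(X)=m(u_jX),\qquad U_jp(b)=p(a+u_j(b-a)).
\]
Let $\Phi$ be a finite product of variables chosen from $f(x)$, the $m(X)$, the $p(b)$ and their conjugates. All factors are bounded by $1$, so $U_j\Phi\to\Phi$ in $L^2$ by Claim \ref{densities}(i).

Let $w$ be either $f(y)-m(Y)$ or $f(x')-p(a')$. The variables $U_jw$ are pairwise orthogonal by Claim \ref{densities}(ii), applied with $s=1$ in the first case and with $s=\eps$ in the second. So they tend weakly to $0$, and
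\[
\Ex(\Phi w)=\Ex(U_j\Phi\cdot U_jw)\to0.
\]
Hence $\Ex(\Phi w)=0$. The products $\Phi$ span a dense subspace of the $L^2$ space of the $\sigma$-algebra generated by $\cG$ and $f(x)$. It follows that
\[
\Ex(f(y)\mid\cG,f(x))=m(Y),\qquad \Ex(f(x')\mid\cG,f(x))=p(a').
\]
The same argument applies with $x$ and $x'$ exchanged. A distribution on the colors is determined by its mean, so the first statement is proved.

For the second statement, repeat the argument with the translations by $1/j$, with $w=f(x)-m(0)$, and with $\Phi$ a product of coarse densities and their conjugates. This gives $\Ex(f(x)\mid\cM)=m(0)$. Since $\Ex(f(x)\mid\cG)=p(a)$ and $\cM\subset\cG$, we are done.
\end{proof}

\section{\bf Proof of assertion (b)}

Let $a,a'\in\A$ be such that $v=a'-a$ has length $1$. The near sites $x=\eps a$ and $x'=\eps a'$ form a forbidden triple with each of the four far sites
\begin{equation}\label{apexes}
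(x_n+ve^{\pm i\gamma_n}),\qquad (x'_n-ve^{\pm i\gamma_n}).
\end{equation}
These lie at the points $Y=\pm ve^{\pm i\gamma}$, and we say that such a point $Y$ \emph{fits} the pair $a,a'$.

Condition on $\cG$, and on one vertex of a forbidden triple of this kind having color $c$. The events that the other two vertices have color $c$ become disjoint, and by Claim \ref{independence} their probabilities do not change. So, almost surely,
\begin{equation}\label{rule}
\begin{gathered}
\text{if $Y$ fits $a,a'$ and one of the numbers $p_c(a)$, $p_c(a')$, $m_c(Y)$ is positive,}\\
\text{then the other two add up to at most $1$.}
\end{gathered}
\end{equation}
Since $\A$ is countable, almost sure statements of this kind hold for all choices of points simultaneously.

\begin{claim}\label{half}
Almost surely, $0<m_c(X)<1/2$ for every $X\in\A$ and every color $c$.
\end{claim}

\begin{proof}
Fix a color $c$ and a point $Y\in\A$ with $|Y|=1$. We first show that the event
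\[
B=\{m_c(0)\ge1/2\ \text{ and }\ m_c(Y)>0\}\in\cM
\]
has probability $0$. Write $1-\eps_ne^{i\gamma_n}=\ell_ne^{-i\alpha_n}$, so that the long sides of $T_n$ have lengths $1$ and $\ell_n$ and enclose the angle $\alpha_n$. Then $\alpha_n/\eps_n\to\sin\gamma$ and $(1-\ell_n)/\eps_n\to\cos\gamma$. For $k\ge1$ define a site $x^k$ by
\[
x^k_n=Y(1-e^{-ik\alpha_n})\quad\text{for even }k,\qquad x^k_n=Y(1-\ell_ne^{-ik\alpha_n})\quad\text{for odd }k.
\]
Each triple $x^k,x^{k+1},Y$ is forbidden. Also, $x^k$ is a near site at $a_k$, where $a_k=ikY\sin\gamma$ for even $k$ and $a_k=Y\cos\gamma+ikY\sin\gamma$ for odd $k$.

Let $I$ and $I_k$ be the indicators of the events $f(Y)=c$ and $f(x^k)=c$. The variable $I(1-I_k-I_{k+1})$ is almost surely nonnegative. By Claim \ref{independence}, its conditional expectation given $\cM$ is $m_c(Y)(1-2m_c(0))$, which is at most $0$ on $B$. Hence $I_k+I_{k+1}=1$ for all $k$, almost surely on $B\cap\{I=1\}$. On this event the alternating average
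\[
Z_N=\frac1{2N}\sum_{k=1}^{2N}(-1)^kI_k
\]
has absolute value $1/2$.

On the other hand, $I_k=(1+2\ip{f(x^k)}{c})/3$. Invariance under multiplication by $\omega$ gives $\Ex f(x^k)=\Ex f(x^k)f(x^l)=0$. So, by \eqref{pair},
\[
\Ex\, I_kI_l=\frac{1+2\rho_\eps(|a_k-a_l|)}{9}\qquad(k\ne l).
\]
As $|k-l|\to\infty$, this tends to the constant $(1+2\mu_\eps(\{0\}))/9$. The signs in $Z_N$ add up to $0$, and therefore $\Ex Z_N^2\to0$. We conclude that $0=\Prob(B\cap\{I=1\})=\Ex(\mathbf 1_B\,m_c(Y))$, and so $\Prob(B)=0$.

By translation invariance, the following holds almost surely for all $X,X'\in\A$ at distance $1$. If $m_c(X)\ge1/2$, then $m_c(X')=0$, and so another color has coarse density at least $1/2$ at $X'$.

Suppose now that $m_c(X)\ge1/2$ for some $X$ and $c$. The Moser spindle \cite{MM} is a connected unit-distance graph with algebraic vertices and chromatic number $4$. Translate it so that $X$ is a vertex. At every vertex we can choose a color of coarse density at least $1/2$, and adjacent vertices then receive different colors. This is impossible. Hence all coarse densities are less than $1/2$. The three densities at a point add up to $1$, so they are also positive.
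\end{proof}

\begin{claim}\label{sum}
Almost surely, $p_c(a)+m_c(Y)\le1$ for every color $c$ and all $a,Y\in\A$ with $|Y|=1$.
\end{claim}

\begin{proof}
By \eqref{rule} and Claim \ref{half},
\begin{equation}\label{edge}
p_c(a)+p_c(a')\le1\qquad\text{whenever }|a-a'|=1.
\end{equation}
Say that $a$ \emph{lacks} $c$ if $p_c(a)=0$, and that $a$ is \emph{pure}, of color $c$, if $p_c(a)=1$.

We first show that if $|a-a'|=1$ and both points lack the same color $c$, then both are pure. Name the other two colors $d$ and $e$ so that $b=p_d(a)\le1/2$. Then \eqref{edge} forces
\[
p_d(a)=p_e(a')=b,\qquad p_e(a)=p_d(a')=1-b.
\]
Take a forbidden triple $x,x',y$ as in \eqref{apexes}, with $y$ at $Y$, and condition on $\cG$. Given $f(y)=d$, the events $f(x)=d$ and $f(x')=d$ are disjoint and their probabilities add up to $1$. So exactly one of them occurs, and $f(x)\ne f(x')$. The same holds given $f(y)=e$. By pairwise independence,
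\[
b\,(1-m_c(Y))=\Prob\big(f(x)=d,\ f(y)\ne c\mid\cG\big)\le\Prob\big(f(x)=d,\ f(x')=e\mid\cG\big)=b^2.
\]
Since $1-m_c(Y)>1/2\ge b$, we get $b=0$, as required.

Next, there are no pure points. Indeed, let $a$ be pure of color $c$, and let $|a-a'|=1$. Complete $a,a'$ to an equilateral triangle $a,a',a''$. By \eqref{edge}, both $a'$ and $a''$ lack $c$. So $a'$ is pure, of a color other than $c$. A Moser spindle with a vertex at $a$ would then be properly $3$-colored, which is impossible. It follows that two points at distance $1$ never lack the same color.

Finally, suppose that $p_c(a)+m_c(Y)>1$. Put
\[
(v,v')=(Ye^{i\pi/6},\,Ye^{-i\pi/6})\ \text{ if }\gamma=\pi/6,\qquad (v,v')=(Ye^{i\pi/3},\,-Ye^{-i\pi/3})\ \text{ if }\gamma=\pi/3.
\]
In either case $|v-v'|=1$, and $Y$ fits both the pair $a,a+v$ and the pair $a,a+v'$. By \eqref{rule}, the points $a+v$ and $a+v'$ both lack $c$, a contradiction.
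\end{proof}

\section{\bf Proof of assertion (c)}

Let $x=0$ and $x'=\eps$, and let $y^1,\dots,y^4$ be the four sites \eqref{apexes} for this pair. They lie at the points $Y_1,\dots,Y_4$ given by $\pm e^{\pm i\gamma}$. For both values of $\gamma$, these points form a rectangle with sides $1$ and $\sqrt3$ and diagonal $2$.

\begin{claim}\label{uniform}
We have $\mu_1=\mu_\eps=0$, so that all coarse and fine densities are uniform. Moreover, almost surely,
\begin{equation}\label{identity}
f(x)f(x')=-\frac12\sum_{j=1}^4\overline{f(y^j)}.
\end{equation}
\end{claim}

\begin{proof}
Consider the $\cG$-measurable variables
\begin{gather*}
p=p(0),\qquad p'=p(1),\qquad q=\frac14\sum_{j=1}^4m(Y_j),\\
S=\frac{|p|^2+|p'|^2}{2},\qquad t=|q|,\qquad z=\ip{p}{p'}+\ip{p+p'}{q}.
\end{gather*}
We begin by bounding $S$ in terms of $t$. By Claim \ref{half} we have $\sum_cq_c^2\le1/2$, so $t\le1/2$ by \eqref{notation}. By Claim \ref{sum} and \eqref{notation}, every color satisfies $p_c\le1-q_c\le h$, where $h=2(1+t)/3\in[2/3,1]$. Therefore $\sum_cp_c^2\le h^2+(1-h)^2$, that is, $|p|^2\le1-3h(1-h)$. The same bound holds for $p'$, and we obtain
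\begin{equation}\label{range}
0\le t\le\frac12,\qquad 0\le S\le\frac{1+2t+4t^2}{3}.
\end{equation}

Next we use the four forbidden triples together. Put
\[
w=f(x)-p,\qquad w'=f(x')-p',\qquad w_j=f(y^j)-m(Y_j),\qquad W=\frac12\sum_{j=1}^4w_j.
\]
Claims \ref{densities}(ii) and \ref{independence} give
\begin{equation}\label{norms}
\Ex|W|^2=1-M,\qquad \Ex(|ww'|^2\mid\cG)=(1-|p|^2)(1-|p'|^2)\le(1-S)^2.
\end{equation}
Let $c,d,e$ be colors which are not all equal, and put $L=\ip{c}{d}+\ip{c+d}{e}$. If two of them agree, then $L=0$ and $\re(cde)=-1/2$. Otherwise $L=-3/2$ and $cde=1$. In both cases
\[
L\le0\qquad\text{and}\qquad 1+2L+2\re(cde)=0.
\]
Apply this to $f(x),f(x'),f(y^j)$ and take conditional expectations. By pairwise independence,
\[
\Ex\big(f(x)f(x')f(y^j)\mid\cG\big)=pp'm(Y_j)+\Ex(ww'w_j\mid\cG).
\]
Averaging over $j$, and using $|pp'|\le S$, we find that $z\le0$ and
\begin{equation}\label{triple}
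\re\Ex(ww'W\mid\cG)=-1-2z-2\re(pp'q)\le-1-2z+2St.
\end{equation}

Now introduce the $\cG$-measurable weight $\lambda=1+\min(S,1/5)$. In the Appendix we check that \eqref{range} implies
\begin{equation}\label{elementary}
\lambda^2(1-S)^2-2\lambda+1+4\lambda St\le-1.95\,S+12\,t^2.
\end{equation}
Also $-4\lambda z\le-4.8\,z$, because $z\le0$ and $\lambda\le1.2$. Combining these bounds with \eqref{norms} and \eqref{triple} gives
\begin{equation}\label{square}
\begin{split}
\Ex\,|\lambda ww'+\overline W|^2&\le\Ex\big[\lambda^2(1-S)^2+2\lambda(-1-2z+2St)\big]+1-M\\
&\le-4.8\,\Ex z-1.95\,\Ex S+12\,\Ex t^2-M.
\end{split}
\end{equation}

The expectations on the right involve only pairs of points. By Claim \ref{densities}(i), the last statement of Claim \ref{independence}, and \eqref{MV},
\begin{gather*}
\Ex S=M+V,\qquad \Ex t^2=\frac{M+\rho_1(1)+\rho_1(\sqrt3)+\rho_1(2)}{4},\\
\Ex z=\rho_\eps(1)+2\rho_1(1)\ge M-0.403\,V+2\rho_1(1).
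\end{gather*}
Substituting into \eqref{square}, we arrive at
\begin{equation}\label{final}
\Ex\,|\lambda ww'+\overline W|^2+0.0156\,V+\int K(\xi)\,d\mu_1(\xi)\le0,
\end{equation}
where
\[
K(\xi)=4.75+6.6\,J_0(\xi)-3J_0(\sqrt3\,\xi)-3J_0(2\xi).
\]
The function $K$ is positive, by \eqref{bessel}. For $\xi\le1.4$ we have $J_0(\xi)\ge0.51$, so $K(\xi)\ge4.75+3.366-6>0$. For $\xi\ge1.4$ we have $\sqrt3\,\xi>2.41$, so $K(\xi)\ge4.75-6.6\cdot0.403-6\cdot0.301>0.28$.

Thus each of the three terms in \eqref{final} vanishes. In particular $\mu_1=0$ and $V=0$, and hence $\mu_\eps=0$. By Claim \ref{densities}(i), all the $m(X)$ and $p(a)$ are then $0$, and $\lambda=1$. The vanishing of the first term of \eqref{final} is now the identity \eqref{identity}.
\end{proof}

\section{\bf Proof of assertion (d)}

\begin{claim}\label{block}
If $\mu_1=\mu_\eps=0$, then the identity \eqref{identity} cannot hold almost surely.
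\end{claim}

\begin{proof}
Let $u$ be the site $(e^{i\gamma_n})$. Rotate the six sites of \eqref{identity} about $x=0$ by $u^2$. This takes $x'=\eps$ to $x''=\eps u^2$, and it takes the set of far sites
\[
P=\{u,\ \overline u,\ x'-u,\ x'-\overline u\}\qquad\text{to}\qquad Q=\{u^3,\ u,\ x''-u^3,\ x''-u\}.
\]
The resulting ten sites are shown in Figure \ref{ten}.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=2.9,line width=0.7pt]
\coordinate (O) at (0,0);
\coordinate (A) at (0.28,0);
\coordinate (B) at (120:0.28);
\coordinate (U) at (60:1);
\coordinate (Pa) at (-60:1);
\path (A) ++(240:1) coordinate (Pb);
\path (A) ++(120:1) coordinate (Pc);
\coordinate (Qa) at (180:1);
\path (B) ++(0:1) coordinate (Qb);
\path (B) ++(240:1) coordinate (Qc);
\foreach \y in {U,Pa,Pb,Pc} {\draw[blue] (O) -- (\y) -- (A);}
\foreach \y in {U,Qa,Qb,Qc} {\draw[red,dashed] (O) -- (\y) -- (B);}
\draw[blue,line width=1.6pt] (O) -- (A);
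\draw[red,line width=1.6pt] (O) -- (B);
\foreach \y in {O,A,B,U,Pa,Pb,Pc,Qa,Qb,Qc} {\filldraw[fill=white] (\y) circle (0.022);}
\node[below=5pt] at (O) {$x$};
\node[right=3pt] at (A) {$x'$};
\node[above left] at (B) {$x''$};
\node[above=2pt] at (U) {$u$};
\end{tikzpicture}
\caption{The ten sites for $\gamma=\pi/3$, with $\eps$ exaggerated. The four triangles on $xx'$ (solid) and the four on $xx''$ (dashed) have one apex in common.}
\label{ten}
\end{figure}

Suppose that \eqref{identity} holds almost surely. By invariance so does its rotated version, and hence
\[
f(x)f(x')=-\frac12\sum_{y\in P}\overline{f(y)},\qquad f(x)f(x'')=-\frac12\sum_{y'\in Q}\overline{f(y')}.
\]
Multiply the first equation by the conjugate of the second. Since $|f(x)|=1$, we obtain
\begin{equation}\label{clash}
\Ex\, f(x')\overline{f(x'')}=\frac14\sum_{y\in P}\sum_{y'\in Q}\Ex\, f(y')\overline{f(y)}.
\end{equation}
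We evaluate both sides using \eqref{pair} and $\rho_1=\rho_\eps=0$. The left side is $0$, because $d_\eps(x',x'')=2\sin\gamma$. On the right side, the term with $y=y'=u$ equals $1$. The term with $y=x'-u$ and $y'=x''-u$ is $0$, because again $d_\eps(y,y')=2\sin\gamma$. The six points $\pm e^{-i\gamma}$, $\pm e^{i\gamma}$, $\pm e^{3i\gamma}$ are distinct, so the other fourteen terms have $d_1(y,y')>0$ and also vanish. Thus \eqref{clash} reads $0=1/4$.
\end{proof}

Claims \ref{uniform} and \ref{block} contradict each other, and Theorem \ref{main} is proved.

\section{\bf Comments}

By compactness, each triangle $T$ in Theorem \ref{main} has a finite witness, that is, a finite set of points all of whose $3$-colorings contain a monochromatic copy of $T$. Unlike the proofs in \cite{degrey} and \cite{EI}, ours does not exhibit such a set, and it gives no value of $\delta$. An explicit witness would also make the result independent of Theorem \ref{rigidity}. That theorem enters only in Claim \ref{finite}, and it is the reason for assuming that the side lengths are algebraic.

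The angles $120^\circ$ and $150^\circ$ matter mainly at the end of the proof of Claim \ref{sum}, where a single far point fits two sides of an equilateral triangle. They also keep the estimate for $K$ short. Does every sufficiently thin triangle require four colors? Thin isosceles triangles would need a new idea, since their base belongs to only two congruent copies and our argument uses four. For the same reason we do not treat the variant in which mirror images are not counted.

Finally, we now know that
\[
4\le\max_T\chi(\mathbb{E}^2,T)\le\chi(\mathbb{E}^2)\le7,
\]
where $\chi(\mathbb{E}^2)$ is the chromatic number of the plane. Is there a triangle which requires five colors? Is the middle inequality an equality?

\section{\bf Appendix}

We verify that \eqref{range} implies \eqref{elementary}. We have to show that
\[
G=\lambda^2(1-S)^2-2\lambda+1+4\lambda St+1.95\,S-12\,t^2\le0.
\]
If $S\le1/5$, then $\lambda=1+S\le1.2$, and
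\[
G=-0.05\,S-2S^2+S^4+4\lambda St-12\,t^2\le-S^2+4.8\,St-12\,t^2\le0,
\]
because $4.8^2<48$. If $S\ge1/5$, then $\lambda=1.2$, and
\[
G=0.04-0.93\,S+1.44\,S^2+4.8\,St-12\,t^2.
\]
This is convex in $S$, so it is enough to check the two ends of the interval $1/5\le S\le(1+2t+4t^2)/3$. At the left end $G=-0.0884+0.96\,t-12\,t^2$, which has negative discriminant and is therefore negative. At the right end,
\begin{align*}
-G&=0.11-1.62\,t+8.12\,t^2-8.96\,t^3-2.56\,t^4\\
&=(1-2t)\,(0.11-1.5\,t+5.12\,t^2+1.28\,t^3)+0.1\,t.
\end{align*}
The quadratic $0.11-1.5\,t+5.12\,t^2$ is positive, since $1.5^2=2.25<2.2528=4\cdot0.11\cdot5.12$. As $0\le t\le1/2$, it follows that $G\le0$.

\begin{thebibliography}{99}

\bibitem{AP} O. Aichholzer and D. Perz, Triangles in the colored Euclidean plane, \emph{35th European Workshop on Computational Geometry}, 2019.

\bibitem{bukh} B. Bukh, Measurable sets with excluded distances, \emph{Geom. Funct. Anal.} {\bf 18} (2008), 668--697.

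\bibitem{degrey} A. D. N. J. de Grey, The chromatic number of the plane is at least 5, \emph{Geombinatorics} {\bf 28} (2018), 18--31.

\bibitem{EGMRSS} P. Erd\H{o}s, R. L. Graham, P. Montgomery, B. L. Rothschild, J. Spencer and E. G. Straus, Euclidean Ramsey theorems III, in \emph{Infinite and Finite Sets}, Colloq. Math. Soc. J\'anos Bolyai {\bf 10}, North-Holland, 1975, 559--583.

\bibitem{EI} G. Exoo and D. Ismailescu, The chromatic number of the plane is at least 5: a new proof, \emph{Discrete Comput. Geom.} {\bf 64} (2020), 216--226.

\bibitem{graham} R. L. Graham, Euclidean Ramsey theory, Chapter 11 of \emph{Handbook of Discrete and Computational Geometry}, 3rd edition, CRC Press, 2018.

\bibitem{GT} R. Graham and E. Tressler, Open problems in Euclidean Ramsey theory, in \emph{Ramsey Theory}, Progr. Math. {\bf 285}, Birkh\"auser, 2011, 115--120.

\bibitem{KKV} M. Koshelev, A. Kupavskii and V. Voronov, Ordinary and measurable colorings of Euclidean three-space, arXiv:2610.18907.

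\bibitem{MM} L. Moser and W. Moser, Solution to Problem 10, \emph{Canad. Math. Bull.} {\bf 4} (1961), 187--189.

\bibitem{MZKSP} K. Mundinger, M. Zimmer, A. Kiem, C. Spiegel and S. Pokutta, Neural discovery in mathematics: do machines dream of colored planes?, \emph{International Conference on Machine Learning}, 2025.

\bibitem{OV} F. M. de Oliveira Filho and F. Vallentin, Fourier analysis, linear programming, and densities of distance avoiding sets in $\mathbb{R}^n$, \emph{J. Eur. Math. Soc.} {\bf 12} (2010), 1417--1428.

\bibitem{openai} OpenAI, The Euclidean plane is not five-colorable, preprint, 23 September 2026, \url{https://github.com/openai/math}.

\bibitem{RS} T. Rauch-M\"uller and A. Sagdeev, Monochromatic or rainbow triangles in the triangular lattice, arXiv:2611.13066.

\bibitem{shader} L. E. Shader, All right triangles are Ramsey in $E^2$!, \emph{J. Combin. Theory Ser. A} {\bf 20} (1976), 385--389.

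\bibitem{shkredov} I. D. Shkredov, On some problems of Euclidean Ramsey theory, arXiv:1507.02727.

\end{thebibliography}

\end{document}
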